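\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Determination of a moving medium from travel times]{Determination of the sound speed and the flow of a moving medium from travel times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether acoustic travel times determine both the sound speed and the velocity of a steady subsonic flow. In the linearization at a fluid at rest, the potential part of the flow is invisible. We prove that the nonlinear problem behaves differently in dimension $n\geq3$: near a strictly convex boundary point, the travel times determine a generic smooth medium, with no gauge freedom. If the normal velocity is given on the boundary, uniqueness also holds among incompressible flows, among flows conserving mass with a given density law, and under an explicit condition on the strain. The results are global under a convex foliation condition. Neither analyticity nor a small Mach number is assumed.
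\end{abstract}

\maketitle

\section{Introduction}
We study the recovery of a moving medium from the travel times of sound. A \emph{medium} consists of a smooth sound speed $c(x)$ and a smooth flow velocity $W(x)$ with $|W|<c$. Its \emph{rays} are the curves $x(t)$ given by the Hamiltonian system
\begin{equation}\label{rays}
\dot x=c\,\frac{\xi}{|\xi|}+W,\qquad \dot\xi=-|\xi|\nabla c-(\nabla W)^T\xi,\qquad c|\xi|+W\cdot\xi=1 .
\end{equation}
Finding $(c,W)$ from the times that rays take to cross a region is the basic problem of acoustic tomography of currents and winds, see \cite{MWW,JSV}.

The problem is usually treated to first order in $W$. The difference between reciprocal travel times is then proportional to the integral of $W/c^2$ along a ray of the medium at rest. This integral vanishes on gradients of functions that are constant on the boundary, and the corresponding flows are known as \emph{invisible flows} \cite{No89,BH,No92}. For the nonlinear problem, layered media were treated in \cite{GMM}. In general the rays are geodesics of a Randers metric. The rigidity theorems of Dairbekov, Paternain, Stefanov and Uhlmann \cite{DPSU} and of M\"onkk\"onen \cite{Mo} determine certain classes of these metrics up to a diffeomorphism and an exact one-form. The conclusion drawn in \cite{Mo} for a moving medium is again of first order in $W/c$, and leaves the potential part undetermined. There are uniqueness results for other data: boundary values of waves in slowly moving media \cite{Es,AN}, and active interior measurements for the compressible Euler equations \cite{UYZ}.

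The goal of this paper is to prove that travel times determine $c$ and $W$ themselves. To our knowledge, this was not known for three-dimensional media without symmetry, even for incompressible flows.

\subsection{Problem setup and main results}
Let $\Omega\subset\R^n$, $n\geq3$, be a bounded domain with smooth boundary and outer unit normal $\nu$. Let $r$ be a boundary defining function, positive in $\Omega$. All media are smooth on $\Ob$.

\begin{definition}
The boundary is \emph{strictly convex at $p\in\p\Omega$} for a medium if $(r\circ\gamma)''(0)<0$ for every ray $\gamma$ tangent to $\p\Omega$ at $\gamma(0)=p$.
\end{definition}

In this case, for $x,y\in\p\Omega$ near $p$ there is a unique short ray from $x$ to $y$. We denote its duration by $T(x,y)$. The global measurement is the set
$$\mathcal T=\{(x,\xi_0',y,\xi_1',T)\},$$
which lists, for every ray that crosses $\Omega$ between two boundary points, its endpoints $x,y$, the tangential parts $\xi_0',\xi_1'$ of $\xi$ at these points, and its duration $T$. If boundary points are joined by unique rays depending smoothly on the endpoints, then $\xi_0'=-d_xT$ and $\xi_1'=d_yT$, so $\mathcal T$ is equivalent to the function $T$ on $\p\Omega\times\p\Omega$.

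\begin{definition}
The \emph{strain} of $W$ is $S=\frac12(\nabla W+\nabla W^T)$. A hyperplane at $x$ is \emph{shear-free} if $S(x)(v,v)$ takes the same value on all its unit vectors $v$. A smooth hypersurface without boundary, not necessarily closed, is shear-free if all its tangent hyperplanes are.
\end{definition}

Our first result is local. Throughout, $k=n(n+1)$, and $J^k$ is the space of $k$-jets at a point of maps $\R^n\to\R\times\R^n$.

\begin{theorem}[Local determination]\label{local}
There is a closed semialgebraic set $\Sigma\subset J^k$ of codimension greater than $n$, depending only on $n$, with the following property. Let $(c_j,W_j)$, $j=1,2$, be media for which $\p\Omega$ is strictly convex at $p$, and suppose that $T_1=T_2$ near $(p,p)$. Assume one of the following.
\begin{itemize}
\item[(A)] The $k$-jet of $(c_1,W_1)$ at $p$ is not in $\Sigma$.
\item[(B)] $W_1\cdot\nu=W_2\cdot\nu$ on $\p\Omega$ near $p$. There is a smooth function $R(x,c)>0$ such that $\dv(R(x,c_j)W_j)=0$ near $p$ for $j=1,2$, and $c_1R+|W_1|^2\p_cR>0$ at $(p,c_1(p))$.
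\item[(C)] $W_1\cdot\nu=W_2\cdot\nu$ on $\p\Omega$ near $p$, and the strain of $W_1$ has simple eigenvalues at $p$. If $n=3$, no shear-free surface of $W_1$ contained in $\Ob$ meets $\p\Omega$ near $p$.
\end{itemize}
Then $c_1=c_2$ and $W_1=W_2$ in a neighborhood of $p$ in $\Ob$.
\end{theorem}

The equation in (B) is conservation of mass with density $R$. It covers incompressible flows ($R=1$), flows with a given background density ($R=R(x)$), and isentropic polytropic gases ($R$ a positive power of $c$). In all three cases the inequality in (B) is automatic.

\begin{theorem}[Global determination]\label{global}
Let $(c_j,W_j)$, $j=1,2$, be media for which $\p\Omega$ is strictly convex everywhere. Suppose that there is $\rho\in C^\infty(\Ob)$ such that, along the rays of the first medium,
\begin{equation}\label{foliation}
(\rho\circ\gamma)''>0\quad\text{whenever}\quad(\rho\circ\gamma)'=0 .
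\end{equation}
Assume one of the following.
\begin{itemize}
\item[(A)] The $k$-jet of $(c_1,W_1)$ avoids $\Sigma$ on $\Ob$.
\item[(B)] $W_1\cdot\nu=W_2\cdot\nu$ on $\p\Omega$, and the equations and the inequality in Theorem~\ref{local}\,(B) hold throughout $\Ob$.
\item[(C)] $W_1\cdot\nu=W_2\cdot\nu$ on $\p\Omega$, and the strain of $W_1$ has simple eigenvalues on $\Ob$. If $n=3$, no shear-free surface of $W_1$ in $\Ob$ meets $\p\Omega$, and the restriction of $\rho$ to such a surface has no local maximum.
\end{itemize}
If $\mathcal T_1=\mathcal T_2$, then $c_1=c_2$ and $W_1=W_2$ in $\Omega$.
\end{theorem}

Condition \eqref{foliation} is a convex foliation condition as in \cite{UV,SUV16}. For example, it holds with $\rho=|x|^2$ if the medium is $C^1$-close to a constant one.

\begin{remark}
The media satisfying (A) on $\Ob$ form a $C^k$-open and $C^\infty$-dense set. Indeed, fix a medium. The polynomials of degree at most $k$ whose addition violates (A) lie in the image of $\Ob\times\Sigma$ under a smooth map, so they form a null set. Hence a generic flow is determined in full, including its potential part, without boundary values or a conservation law.
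\end{remark}

Some hypothesis like (A), (B) or (C) is necessary. Section~\ref{sec:global} gives infinite-dimensional families of media with the same data. It also gives an explicit flow with $T(x,y)=T(y,x)$ to which (C) applies. The case $n=2$ is not treated here.

\subsection{Methodology}
The proof has two steps. We first determine the Randers metric near $p$ up to gauge. For Riemannian metrics this is the local theorem of Stefanov, Uhlmann and Vasy \cite{SUV21}. With a one-form present, Zhou proved the linearized statement \cite{Zh1} and the nonlinear one in a fixed conformal class \cite{Zh2}. In our problem the conformal class depends on $W$, so we prove the general case. We determine the boundary jet as in \cite{LSU,DPSU}, and compare the two ray flows by the Stefanov-Uhlmann identity \cite{SU98}. We then estimate the ray transform on nearly tangent rays with an exponential weight. Such weights were introduced by Uhlmann and Vasy \cite{UV}, and the scaling with a large parameter appears in \cite{Va}. The quadratic remainder is absorbed by interpolation, as in \cite{SU09}, combined with an iteration in the large parameter that tolerates any finite loss of derivatives.

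In the second step we show that no nontrivial gauge transformation takes the first medium to another medium. In Eskin's model of a slowly moving medium \cite{Es}, the spatial coefficients are fixed, which forces the diffeomorphism to be the identity. Here the diffeomorphism and the exact form are coupled by an overdetermined nonlinear system. We treat it by counting jets in case (A), and by boundary determination and unique continuation in cases (B) and (C).

Section~\ref{sec:prelim} contains the preliminary analysis. The two steps are carried out in Sections~\ref{sec:randers} and \ref{sec:gauge}, and Theorem~\ref{global} is proved in Section~\ref{sec:global}. Three analytic lemmas are collected in Appendix~\ref{sec:app}.

\section{Some preliminary analysis}\label{sec:prelim}
In this section we describe the gauge, determine the boundary jet up to gauge, and linearize the travel time. The constants $C$ and $N$ may change from line to line. We write $\Theta$ for a smooth cutoff, in any dimension, equal to $1$ on the unit ball and supported in the ball of radius $2$.

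\subsection{The Randers metric of a medium}
Put $\lambda=c^2-|W|^2>0$. The time $F(x,v)$ needed for a displacement $v$ solves $|v-FW|=cF$. Thus
\begin{equation}\label{randers}
F=\alpha+\beta,\qquad \beta(v)=-\frac{W\cdot v}{\lambda},\qquad \alpha(v)^2=\frac{|v|^2}{\lambda}+\beta(v)^2 ,
\end{equation}
and the rays \eqref{rays} are the unit speed geodesics of $F$, see \cite{BRS}.

A general \emph{Randers metric} is the sum of a Riemannian norm $\alpha$ and a one-form $\beta$ with $|\beta|_\alpha<1$. We still call its oriented geodesics rays. Parametrized by $\alpha$-arclength, they solve
\begin{equation}\label{lorentz}
\nabla_{\dot\gamma}\dot\gamma=\mathsf J\dot\gamma ,
\end{equation}
where $\nabla$ is the Levi-Civita connection of $\alpha$ and $\mathsf J$ is a skew tensor determined by $d\beta$.

Extend $F$ smoothly past $\p\Omega$. For nearby points the distance $d(z,x)$ is realized by a unique short ray $\gamma$. It is smooth off the diagonal, with $d_xd(z,x)=\p_vF(x,\dot\gamma)$. Near a strictly convex point, every critical point of $r\circ\gamma$ is a strict local maximum. A short ray therefore meets $\Omega$ in a single interval, and $T=d$ on pairs of boundary points.

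A \emph{gauge transformation} near $p$ is a map $F\mapsto\psi^*F-d\phi$, where $\psi$ is a local diffeomorphism of $\Ob$, and $\psi=\mathrm{id}$, $\phi=0$ on $\p\Omega$. It takes rays to rays, and preserves $T$ and strict convexity.

By a \emph{pair} $f=(g,\theta)$ we mean a symmetric $2$-tensor and a one-form. Given two Randers metrics, we use $\alpha_1$ to regard pairs as functions:
$$f(x,v)=\frac{g(v,v)}{2\alpha_1(v)}+\theta(v).$$
The integral $\int_\gamma f$ does not depend on the parametrization of the oriented curve $\gamma$. The \emph{difference} of the two metrics is the pair
\begin{equation}\label{difference}
f=(\alpha_2^2-\alpha_1^2,\ \beta_2-\beta_1).
\end{equation}
It satisfies $F_2-F_1=f(x,v)+O(|f(x)|^2|v|)$.

\subsection{The jet at a convex boundary point}
\begin{lemma}\label{jet}
Let $F_1,F_2$ be Randers metrics for which $\p\Omega$ is strictly convex at $p$, with $T_1=T_2$ near $(p,p)$. After a gauge transformation of $F_2$, the metrics have smooth extensions near $p$ that agree outside $\Omega$. Moreover, $d_1(z,x)=d_2(z,x)$ for $z,x\notin\Omega$ near $p$.
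\end{lemma}
\begin{proof}
Letting $y\to x$ in $T_j(x,y)$ gives $F_1=F_2$ on $T\p\Omega$. Their even and odd parts agree there as well. Pull back $F_2$ so that $\alpha_1$ and $\alpha_2$ have the same boundary normal coordinates $(x',x_n)$. Then subtract $d\phi$, where $\phi=\int_0^{x_n}(\beta_2-\beta_1)(\p_n)\,dx_n$. The difference $f$ now has only tangential components and vanishes on $\p\Omega$.

Suppose that $f$ is not flat along $\p\Omega$ near $p$. Then $f=x_n^l(g_l,\theta_l)$ for some $l\geq1$, with $(g_l,\theta_l)\neq0$ at a boundary point $x_0$, and
$$F_2-F_1=x_n^l\Big(\frac{g_l(v,v)}{\alpha_1(v)+\alpha_2(v)}+\theta_l(v)\Big).$$
The bracket is nonzero at $(x_0,v_0)$ for some tangent vector $v_0$. By symmetry we may assume it is negative. Let $y\to x_0$ along $\p\Omega$ in the direction $v_0$. The $F_1$-ray from $x_0$ to $y$ runs in $x_n>0$ with direction close to $v_0$. Its $F_2$-length is therefore less than $T_1(x_0,y)$, a contradiction.

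So $f$ is flat, and we extend it by zero. Replacing the part in $\Omega$ of a short $F_1$-ray by the $F_2$-ray with the same endpoints gives $d_2\leq d_1$ on exterior pairs. The reverse inequality follows in the same way.
\end{proof}

\subsection{Stefanov-Uhlmann identity}
Let $X_j(s,\zeta)$ be the geodesic flows on the tangent bundle, with generators $V_j$. Differentiating $X_2(s-s',X_1(s',\zeta))$ in $s'$ gives the identity of \cite{SU98}:
\begin{equation}\label{SU}
X_1(s,\zeta)-X_2(s,\zeta)=\int_0^s\frac{\p X_2}{\p\zeta}\big(s-s',X_1(s',\zeta)\big)\,(V_1-V_2)\big(X_1(s',\zeta)\big)\,ds'.
\end{equation}
What matters for us is that $V_1-V_2$ is evaluated only along the first ray.

\begin{lemma}\label{quadratic}
Let $U$ be a small neighborhood of $p$, and let $\ell_0>0$. For every short $F_1$-ray $\gamma\subset U$ from $z$ to $x$ of length at least $\ell_0$, the difference \eqref{difference} satisfies
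$$\Big|d_2(z,x)-d_1(z,x)-\int_\gamma f\Big|\leq C\sup_\gamma\,(|f|+|\nabla f|)^2 .$$
\end{lemma}
\begin{proof}
Let $\delta=\sup_\gamma(|f|+|\nabla f|)$, which we may assume small. Parametrize $\gamma$ on $[0,1]$ with constant speed. By \eqref{SU}, the $F_2$-geodesic with the same initial velocity is $O(\delta)$-close to $\gamma$ in $C^1$. The exponential map of $F_2$ at $z$ has a Lipschitz inverse on $U$, so the $F_2$-geodesic $\gamma_2$ from $z$ to $x$ is also $O(\delta)$-close to $\gamma$ in $C^1$. Since $\gamma_2$ is critical for the $F_2$-length,
$$d_2(z,x)=\int_\gamma F_2+O(\delta^2)=d_1(z,x)+\int_\gamma f+O(\delta^2).\qedhere$$
\end{proof}

\section{Determination of the Randers metric up to gauge}\label{sec:randers}
In this section $F_1,F_2$ are as in Lemma~\ref{jet}, and all rays are rays of $F_1$. We prove a weighted estimate for the ray transform and apply it to the difference $f$.

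For a function $u_0$ and a one-form $u_1$, write $u=(u_0,u_1)$ and
$$u(x,v)=u_0+\frac{u_1(v)}{\alpha_1(v)},\qquad Du=(2\,\mathrm{sym}\nabla u_1,\ du_0+u_1\circ\mathsf J).$$
By \eqref{lorentz}, along every ray,
\begin{equation}\label{potential}
\frac{d}{dt}u(\gamma,\dot\gamma)=(Du)(\gamma,\dot\gamma).
\end{equation}

\subsection{Nearly tangent rays}
Choose coordinates $x=(x',x_n)$ centered at $p$ in which $\alpha_1$ is Euclidean at $0$. As $x_n$ we take a positive multiple of $r+\varepsilon_0|x-p|^2$, with $\varepsilon_0>0$ small. Then
\begin{equation}\label{parabola}
\Ob\subset\{x_n\geq|x|^2/C\}\quad\text{near }0 .
\end{equation}
Along the $\alpha_1$-unit speed ray through $0$ with velocity $(\omega,0)$, $\omega\in S^{n-2}$, we have $\ddot x_n(0)=-\kappa(\omega)<0$. Put $b(\omega)=\kappa(\omega)^{-1/2}\omega$.

Let $\gamma_{a,\omega}$ be the ray through $a$ in the direction $(\omega,0)$. By Taylor's formula it has a parametrization, smooth in $(a,\omega,t)$, whose $n$-th coordinate is $a_n-t^2/2$. Fix $t_0$ small and then $r_0\ll t_0^2$. For $|a|\leq r_0$, the segment $|t|\leq t_0$ lies in $U$ and its endpoints lie in $x_n<-r_0$. For any pair $f$, set
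$$If(a,\omega)=\int_{-t_0}^{t_0}f(\gamma_{a,\omega},\dot\gamma_{a,\omega})\,dt .$$

For small $(x,t)$ there is a unique $a=a(x,\omega,t)$ with $\gamma_{a,\omega}(t)=x$. Let $I^-f(x,\omega,t)$ and $I^+f(x,\omega,t)$ be the integrals of $f$ along this ray over $[-t_0,t]$ and $[t,t_0]$. Along this ray,
$$\gamma(t')=x+(t'-t)\Big(B,-\frac{t+t'}2\Big),\qquad\dot\gamma(t')=(V,-t'),\qquad\alpha_1(\dot\gamma(t'))=A .$$
Here $(B,V,A)$ is a smooth function of $(x,\omega,t,t')$, equal to $(b,b,|b|)$ when $x=0$ and $t=t'=0$.

Let $\tau$ be a large parameter and $h=\tau^{-1/2}$. We use the variables
$$x=(hy',h^2y_n),\qquad t=h\sigma,\quad t'=h\sigma',\qquad s=\sigma'-\sigma,\quad m=\frac{\sigma+\sigma'}2 .$$
Let $\tilde f(y)$ be obtained from $e^{-y_n}f(x)$ by multiplying each component by one factor $h$ for each of its indices equal to $n$. For $\chi\in C_c^\infty(S^{n-2}\times\R)$, define
\begin{equation}\label{averages}
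\begin{split}
\mathcal B^\pm_\chi f(y)&:=e^{-y_n}h^{-1}\int\chi(\omega,\sigma)\,I^\pm f(x,\omega,h\sigma)\,d\sigma\,d\omega\\
&=\int_{\pm s>0}\chi(\omega,\sigma)\,e^{(\sigma^2-\sigma'^2)/2}\,P\big[\tilde f\big(y+s(B,-m)\big)\big]\,d\sigma'd\sigma\,d\omega ,
\end{split}
\end{equation}
where $|\sigma'|\leq t_0/h$ and
$$P[(g,\theta)]=\frac{g(v,v)}{2A}+\theta(v),\qquad v=(V,-\sigma').$$

\subsection{The model operators}
Let $\mathcal A^\pm_\chi\tilde f$ be the last integral in \eqref{averages}, with $(B,V,A)$ replaced by $(b,b,|b|)$ and no bound on $\sigma'$. These operators are Fourier multipliers on $\R^n_y$. Put $q=-\sigma/|b(\omega)|$, and let $\mathcal G$ be the span of the functions $1,\omega_1,\dots,\omega_{n-1},q$. Fix real $\chi_0,\dots,\chi_n\in C_c^\infty(S^{n-2}\times\R)$ dual to this basis under integration.

\begin{lemma}\label{model}
There are finitely many $\chi_l'\in C_c^\infty(S^{n-2}\times\R)$ such that
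\begin{equation}\label{modelest}
\|\tilde f\|_{L^2}\leq C\sum_{j=0}^n\|\mathcal A^-_{\chi_j}\tilde f\|_{H^1}+C\sum_l\|(\mathcal A^-_{\chi'_l}+\mathcal A^+_{\chi'_l})\tilde f\|_{H^1}.
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{symbol}, the multipliers times $\langle\xi\rangle$ extend continuously to the radial compactification of $\R^n_\xi$. Fix a point of this compact set. Suppose that a constant complex pair $(g,\theta)$ is annihilated there by the multipliers of all $\mathcal A^-_{\chi_j}$ and of all $\mathcal A^-_\chi+\mathcal A^+_\chi$. We show that $(g,\theta)=0$. Finitely many $\chi$ then suffice near that point, and \eqref{modelest} follows from compactness and Plancherel's theorem.

In the model,
$$P=|b|\,\big(\tfrac12g(v,v)+\theta(v)\big),\qquad v=(\omega,q).$$
By parity and homogeneity in $v$, it is enough to show that $P=0$.

\emph{Finite $\xi$.} The multiplier of $\mathcal A^\pm_\chi$ applied to $(g,\theta)$ is $\int\chi U^\pm$, where
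$$U^\pm(\omega,\sigma)=\int_{\pm(\sigma'-\sigma)>0}e^{i(\sigma'-\sigma)b\cdot\xi'+(1+i\xi_n)(\sigma^2-\sigma'^2)/2}\,P(\omega,\sigma')\,d\sigma'.$$
Consider
$$L=\p_\sigma+ib\cdot\xi'-(1+i\xi_n)\sigma=|b|\big(i\omega\cdot\xi'+(1+i\xi_n)q-\kappa\,\p_q\big).$$
Since $1+i\xi_n\neq0$, matching the coefficients of $q^2$ and $q$ gives $P=LG+P_0(\omega)$ with $G\in\mathcal G$. The term $LG$ contributes $\mp G$ to $U^\pm$. Thus $0=U^-+U^+$ equals $P_0(\omega)$ times a nonzero Gaussian integral. Hence $P_0=0$ and $U^-=G$. The conditions $\int\chi_jU^-=0$ give $G=0$.

\emph{The point at infinity in the direction $\zeta\in S^{n-1}$.} By Lemma~\ref{symbol}, the limits of $|\xi|U^\pm$ are the distributions
$$\pm iP\,(\ell\pm i0)^{-1},\qquad\ell=|b|\,v\cdot\zeta .$$
Their sum is $2\pi P\,\delta(\ell)$, so $P=0$ on $\{(\omega,q):v\cdot\zeta=0\}$. This set is invariant under $v\mapsto-v$. Because $n\geq3$, the cone over it is dense in $\zeta^\perp$. So $g(v,v)$ and $\theta(v)$ vanish on $\zeta^\perp$ and are divisible by $v\cdot\zeta$. That is, $P=i\ell G$ with $G\in\mathcal G$. The limit of $|\xi|U^-$ is then $G$, and again $G=0$.
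\end{proof}

\subsection{A weighted estimate}
\begin{proposition}\label{linear}
Let $\varepsilon>0$ be sufficiently small, and let $f$ be a smooth pair supported in $\{|x|\leq\varepsilon,\ x_n\geq0\}$. There are $C,N,\delta>0$ such that, for every large $\tau$, some smooth $u$ supported in $\{|x|\leq2\varepsilon\}$ satisfies
$$\|e^{-\tau x_n}(f-Du)\|_{L^2}\leq C\tau^N\Big(e^{-\delta\tau}+\sup_{|a|\leq r_0/2,\ \omega}e^{-\tau a_n}\big(|If|+|\nabla_aIf|\big)\Big).$$
\end{proposition}
\begin{proof}
We choose small constants $\eta$, $\varepsilon\ll\eta$ and $\varepsilon_1\ll\varepsilon$, in this order. Only the finitely many test functions of Lemma~\ref{model} occur, so $\sigma$ is bounded.

\emph{Step 1: comparison with the model.} In \eqref{averages}, replace $B$ by
$$B_\eta=b+\Theta\big((x,t,t')/\eta\big)(B-b),$$
and modify $V$ and $A$ in the same way. With no bound on $\sigma'$, this defines operators $\mathcal A^\pm_{\chi,\eta}$ on all of $\R^n_y$. We claim that
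\begin{equation}\label{close}
\|\mathcal A^\pm_{\chi,\eta}-\mathcal A^\pm_\chi\|_{L^2\to H^1}\leq C\eta\qquad(h\leq\eta).
\end{equation}

Call a function \emph{small} if it is $\eta$ times a function of $(x/\eta,\omega,hs/\eta,hm/\eta)$ that is bounded with all its derivatives, uniformly in $\eta$ and $h$. A small function is $O(\eta)$ together with all its derivatives in $(y,\omega,s,m)$. The modified coefficients differ from $(b,b,|b|)$ by small functions. For fixed $y$, substitute
$$\hat\omega=\frac{B_\eta}{|B_\eta|},\qquad\hat s=\Lambda s,\qquad\hat m=\frac m\Lambda,\qquad\text{where }\Lambda=\frac{|B_\eta|}{|b(\hat\omega)|}.$$
Then $s(B_\eta,-m)=\hat s(b(\hat\omega),-\hat m)$, and $\hat s$ has the sign of $s$.

In the variables $(\omega,hs/\eta,hm/\eta)$ this substitution is an $O(\eta)$ perturbation of the identity in $C^\infty$, supported in a fixed compact set. It is therefore a diffeomorphism. The functions $\hat\omega-\omega$, $\Lambda-1$ and the Jacobian minus $1$ are small in the new variables too. The function $\chi(\omega,\sigma)e^{(\sigma^2-\sigma'^2)/2}$ is Schwartz in $(s,m)$. It follows that the difference in \eqref{close} is an operator as in Lemma~\ref{symbol}, whose amplitude has all seminorms $O(\eta)$. This proves \eqref{close}. We fix $\eta$ so small that \eqref{modelest} holds for the operators $\mathcal A^\pm_{\chi,\eta}$.

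\emph{Step 2: localization.} Insert the factor $\Theta(t'/\varepsilon_1)$ in these operators. Because of the Gaussian in $\sigma'$, this changes each seminorm of the amplitude by an exponentially small amount. So \eqref{modelest} still holds for large $\tau$. The output is now supported within distance $\varepsilon$ of the support of the input, measured in $x$. On pairs supported in $|x|\leq2\varepsilon$, the modification of Step 1 therefore has no effect. We conclude that \eqref{modelest} holds on such pairs for the operators $\widehat{\mathcal B}^\pm_\chi$ obtained by inserting $\Theta(t'/\varepsilon_1)$ in \eqref{averages}.

The Gaussian also shows that, for some $\delta>0$,
\begin{equation}\label{tail}
\widehat{\mathcal B}^\pm_\chi f'-\mathcal B^\pm_\chi f'=O(e^{-\delta\tau})\quad\text{in }C^1(\{|x|\leq3\varepsilon\}),
\end{equation}
whenever $\tilde f'$ and its first derivatives are bounded by a power of $\tau$.

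\emph{Step 3: the choice of $u$.} Define $u(x)$ by the $n+1$ linear equations
$$e^{-y_n}h^{-1}\int\chi_j(\omega,\sigma)\,u\big(x,\dot\gamma(h\sigma)\big)\,d\sigma\,d\omega=\widehat{\mathcal B}^-_{\chi_j}f(y),\qquad j=0,\dots,n .$$
Take as unknowns $u_0$, the first $n-1$ components of $u_1$, and $h$ times its last component. Apart from the factor $e^{-y_n}h^{-1}$, the matrix of this system is within $O(\varepsilon+h)$ of the identity. So $u$ is smooth, supported in $|x|\leq2\varepsilon$, and its derivatives are bounded by powers of $\tau$. It vanishes for $x_n<-Ch^2$, since the rays in question then stay in $x_n<0$. Hence \eqref{tail} applies to both $f$ and $Du$.

By \eqref{potential}, $I^\pm Du=\mp u(x,\dot\gamma)$. On $|x|\leq3\varepsilon$, up to errors $O(e^{-\delta\tau})$ in $C^1$, we obtain $\widehat{\mathcal B}^-_{\chi_j}(f-Du)=0$ and
$$(\widehat{\mathcal B}^-_{\chi'_l}+\widehat{\mathcal B}^+_{\chi'_l})(f-Du)=e^{-y_n}h^{-1}\int\chi_l'\;If\big(a(x,\omega,h\sigma),\omega\big)\,d\sigma\,d\omega .$$
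The left-hand sides vanish for $|x|>3\varepsilon$, and $\tau a_n=y_n+\sigma^2/2=y_n+O(1)$. Now apply Step 2 to $f-Du$. Undoing the scaling costs only a power of $\tau$.
\end{proof}

\subsection{The nonlinear problem}
We can now complete the first step of the proof.

\begin{theorem}\label{gauge}
Let $F_1,F_2$ be Randers metrics for which $\p\Omega$ is strictly convex at $p$, with $T_1=T_2$ near $(p,p)$. Then $\psi^*F_2=F_1+d\phi$ near $p$ for some gauge transformation $(\psi,\phi)$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{jet}. Choose affinely independent unit vectors $v_0,\dots,v_n$ at $0$ with positive last components. Let $z_j\notin\Ob$ be a point shortly before $0$ on the ray with velocity $v_j$. For $x$ near $0$, the last coordinate increases along the ray from $z_j$ to $x$.

We first fix the gauge by solving
$$d_2(z_j,\psi(x))-\phi(x)=d_1(z_j,x),\qquad j=0,\dots,n .$$
At $x=0$ the Jacobian in $(\psi,\phi)$ has the rows $(v_j+\beta_1(0),-1)$ and is invertible. The implicit function theorem gives a smooth solution near $0$. By uniqueness and Lemma~\ref{jet}, it equals $(\mathrm{id},0)$ outside $\Omega$. In particular $\psi-\mathrm{id}$ and $\phi$ are flat at $0$. After a cutoff near $0$ they are as small as we like in any fixed $C^l$ norm, so we may replace $F_2$ by $\psi^*F_2-d\phi$ without changing $U$. The conclusions of Lemma~\ref{jet} persist, and in addition
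\begin{equation}\label{gps}
d_2(z_j,x)=d_1(z_j,x)\quad\text{for $x$ near }0 .
\end{equation}

Fix a small $\varepsilon$. Let $f$ be the difference \eqref{difference} multiplied by $\Theta(x_n/s_1)$. By \eqref{parabola}, $f$ is supported in $\{|x|\leq\varepsilon,\ x_n\geq0\}$ if $s_1$ is small. Define $M(s)$ and $\E(\tau)$ by \eqref{ME} with $w=f$ and a small $\delta\leq s_1$.

The ray $\gamma_{a,\omega}$ lies in $x_n\leq a_n$ and has exterior endpoints. Lemmas~\ref{jet}, \ref{quadratic} and \ref{interp} give $|If(a,\omega)|\leq CM(a_n)^{7/4}$ for $a_n\leq s_1$. Apply Lemma~\ref{interp} once more, to $\Theta(2a/r_0)If(a,\omega)$ with $\omega$ fixed. This gives
$$|If|+|\nabla_aIf|\leq CM(a_n)^{3/2}\qquad(|a|\leq r_0/2,\ a_n\leq s_1).$$
For $a_n\geq s_1$ the left-hand side is bounded. Proposition~\ref{linear} therefore yields
\begin{equation}\label{fDu}
\|e^{-\tau x_n}(f-Du)\|_{L^2}\leq C\tau^N\E(\tau).
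\end{equation}

It remains to estimate $u$. For $|x|\leq2\varepsilon$, let $I_jf(x)$ be the integral of $f$ along the ray from $z_j$ to $x$. By \eqref{gps} and Lemmas~\ref{quadratic} and \ref{interp}, $e^{-\tau x_n}|I_jf|\leq C\E(\tau)$. Since $x_n$ increases along these rays, the Cauchy-Schwarz inequality in polar coordinates about $z_j$ gives
$$\|e^{-\tau x_n}I_j(f-Du)\|_{L^2(|x|\leq2\varepsilon)}\leq C\|e^{-\tau x_n}(f-Du)\|_{L^2}.$$
By \eqref{potential}, $I_jDu(x)$ is the value of $u(x,\cdot)$ in a direction close to $v_j$. These $n+1$ values control $|u(x)|$. Hence $\|e^{-\tau x_n}u\|_{L^2}\leq C\tau^N\E(\tau)$. As $D$ has order one, this and \eqref{fDu} imply
$$\|f\|_{H^{-1}(x_n<s)}\leq C\tau^Ne^{\tau s}\E(\tau)\qquad(s\geq0).$$
By Lemma~\ref{vanish}, $f=0$ near $0$.
\end{proof}

\section{Determination of the sound speed and the flow}\label{sec:gauge}
We return to the two media of Theorem~\ref{local}, and omit the index $1$ from $c_1$, $W_1$, $\lambda_1$. Let $(\psi,\phi)$ be given by Theorem~\ref{gauge}. Separating even and odd parts, we have $\psi^*\alpha_2=\alpha_1$ and $\psi^*\beta_2=\beta_1+d\phi$. Put $\mu=(\lambda_2\circ\psi)/\lambda$. By \eqref{randers}, these relations read
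\begin{gather}
|d\psi\,v|^2=\mu\big(|v|^2+2(W\cdot v)\,d\phi(v)-\lambda\,d\phi(v)^2\big)\quad\text{for all }v,\label{conf}\\
(d\psi)^T(W_2\circ\psi)=\mu\,(W-\lambda\nabla\phi),\qquad(c_2\circ\psi)^2=\mu\lambda+|W_2\circ\psi|^2.\label{second}
\end{gather}
We must show that $\psi=\mathrm{id}$ and $\phi=0$ near $p$.

\subsection{The exceptional jets}
\begin{lemma}\label{sigma}
There is a closed semialgebraic set $\Sigma\subset J^k$ of codimension greater than $n$ with the following property. If \eqref{conf} holds near $x_0$, with $d\psi(x_0)$ invertible and $d\phi(x_0)\neq0$, then the $k$-jet of $(c,W)$ at $x_0$ lies in $\Sigma$.
\end{lemma}
\begin{proof}
Taking a finite union at the end, we may assume that $\p_n\phi(x_0)\neq0$. Let $e_i$ be the standard basis. The vectors $A_i=(\p_n\phi)e_i-(\p_i\phi)e_n$, $i=1,2$, are independent and lie in $\ker d\phi$. So \eqref{conf} gives $\mu=|d\psi A_2|^2/|A_2|^2$ and
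\begin{equation}\label{leaf}
\begin{split}
|A_2|^2\,|d\psi A_1|^2&=|A_1|^2\,|d\psi A_2|^2,\\
|A_2|^2\,(d\psi A_1\cdot d\psi A_2)&=(A_1\cdot A_2)\,|d\psi A_2|^2 .
\end{split}
\end{equation}
The quadratic form $(W\cdot v)\,d\phi(v)$ determines $W$. Thus \eqref{conf} expresses $W$, and then $c=(\lambda+|W|^2)^{1/2}$, as a smooth semialgebraic function of $(\lambda,d\phi,d\psi)$.

Let $\mathcal Z$ be the set of jets $(j^k\lambda,j^{k+1}\phi,j^{k+1}\psi)$ that satisfy \eqref{leaf} to order $k$, with $\lambda>0$, $\p_n\phi\neq0$ and $\det d\psi\neq0$. The $k$-jet of $(c,W)$ lies in the image of $\mathcal Z$ under a semialgebraic map. Let $\Sigma$ be the closure of this image. Then $\dim\Sigma\leq\dim\mathcal Z$, see \cite[Section 2.8]{BCR}.

The linearization of \eqref{leaf} in $\psi$ is a first order operator. At a covector $\zeta$ with $\zeta(A_1)=1$ and $\zeta(A_2)=0$, its symbol is
$$\dot\psi\mapsto|A_2|^2\,(2\,d\psi A_1\cdot\dot\psi,\ d\psi A_2\cdot\dot\psi),$$
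which is onto $\R^2$. Solving recursively for Taylor coefficients, as in the Cauchy-Kovalevskaya theorem, shows that this operator maps $(k+1)$-jets onto $k$-jets. With $N_k=\binom{n+k}{n}$, the $2N_k$ equations defining $\mathcal Z$ therefore have independent differentials, and $\dim\mathcal Z=(n+1)N_{k+1}-N_k$. Since $\dim J^k=(n+1)N_k$ and $k=n(n+1)$,
$$\operatorname{codim}\Sigma\geq N_k\Big(1-\frac{n(n+1)}{k+1}\Big)=\frac{N_k}{k+1}\geq\frac{k+2}2>n .\qedhere$$
\end{proof}

\subsection{The boundary jet of the gauge}
In this subsection and the next we assume (B) or (C). On vectors tangent to $\p\Omega$, \eqref{conf} gives $\mu=1$, and \eqref{second} shows that $W$ and $W_2$ have the same tangential part. Their normal parts agree by assumption, so $F_1=F_2$ at boundary points. There $d\psi$ is an $\alpha_1$-isometry that fixes $T\p\Omega$ and preserves its sides. Hence $d\psi=\mathrm{Id}$ and $d\phi=0$ on $\p\Omega$. We introduce the unknowns
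$$Z=\psi-\mathrm{id}-\phi W,\qquad w=(\phi,Z)=O(r^2).$$

Let $\Q_l$ denote any smooth function of $x$ and the $l$-jet of $w$ that vanishes to second order at the zero jet. Put $EZ=\frac12(\nabla Z+\nabla Z^T)$. The trace of \eqref{conf} expresses $\mu$ as a smooth function of $x$ and the $1$-jet of $w$. Insert
$$d\psi\,v=v+d\phi(v)W+\phi(\nabla W)v+(\nabla Z)v$$
in \eqref{conf}. The terms $2(W\cdot v)\,d\phi(v)$ cancel, and
\begin{equation}\label{strain}
EZ+\phi S=\tfrac12(\mu-1)\,\mathrm{Id}+\Q_1 .
\end{equation}
Modulo $\Q_1$ and terms linear in $(\phi,\nabla Z)$, the relations \eqref{second} become
$$W_2\circ\psi=W-c^2\nabla\phi,\qquad c_2\circ\psi=c-c\,W\cdot\nabla\phi .$$
In case (B), let $m_j=R(x,c_j)W_j$. Then $\operatorname{tr}\big(d(m_2\circ\psi)(d\psi)^{-1}\big)=0=\dv m_1$. Expanding this identity, we find
\begin{equation}\label{mass}
L_B\phi:=cR\,\Delta\phi+(\p_cR)\,\nabla^2\phi(W,W)=\mathcal L(\phi,\nabla\phi,Z,\nabla Z,\nabla^2Z)+\Q_2 .
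\end{equation}
Here $\mathcal L$ is linear with smooth coefficients, and $\Q_2$ is affine in the second derivatives. By the inequality in (B), $L_B$ is elliptic near $p$.

\begin{lemma}\label{flat}
The function $w$ vanishes to infinite order on $\p\Omega$ near $p$.
\end{lemma}
\begin{proof}
We use the following fact, also for complex vectors. If $\zeta\neq0$ and the symmetric product $\zeta\odot X$ is a multiple of $\mathrm{Id}$, then $X=0$. This holds because $\zeta\odot X$ has rank at most $2<n$.

Suppose that $w=O(r^l)$ with $l\geq2$. By \eqref{strain}, the trace-free part of $EZ$ is $O(r^l)$. The fact above, with $\zeta=\nabla r$, gives $Z=O(r^{l+1})$. It remains to show that $\phi=O(r^{l+1})$.

In case (B), $\Q_2=O(r^{2l-3})$, so $L_B\phi=O(r^{l-1})$. The claim follows from ellipticity.

In case (C), apply \eqref{conf} to a unit vector $v$ tangent to a level set of $r$. Then $d\phi(v)=O(r^l)$ and $(\nabla Z)v=O(r^{l+1})$, so
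$$\mu=1+2\phi\,S(v,v)+O(r^{l+1}).$$
Since $\mu$ does not depend on $v$, the function $\phi/r^l$ vanishes at every boundary point whose tangent hyperplane is not shear-free. For $n=3$ these points are dense near $p$, as no open piece of $\p\Omega$ is shear-free there. For $n\geq4$ there are no shear-free hyperplanes. Indeed, one would make some $S-a\,\mathrm{Id}$ have rank at most $2$, while simple eigenvalues force its rank to be at least $n-1$.
\end{proof}

\subsection{Unique continuation}
Extend $w$ by zero and the coefficients smoothly to a neighborhood of $p$. Let $K=\supp w\subset\Ob$. We call a unit vector $\mathbf n$ an \emph{exterior normal} at $x_0\in K$ if some smooth function $\varrho$ has $\varrho(x_0)=0$, $\nabla\varrho(x_0)=-\mathbf n$, and $\varrho\geq0$ on $K$ near $x_0$.

In case (C) with $n=3$, let $S_1<S_2<S_3$ be the eigenvalues of $S$. The quadratic form $S-a\,\mathrm{Id}$ vanishes on a plane only if $a=S_2$, and it then vanishes on exactly two. So there are two smooth fields of shear-free planes near $p$,
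$$\Pi_\pm=\operatorname{span}(e,a_\pm).$$
Here $e$ is a unit eigenvector for $S_2$, the unit vectors $a_\pm$ are orthogonal to $e$, and $(e,a_+,a_-)$ is a frame.

\begin{lemma}\label{ucp}
Suppose that $\mathbf n$ is an exterior normal at a point $x_0\in K$ near $p$. Then we are in case (C) with $n=3$, and $\mathbf n$ is normal to $\Pi_+(x_0)$ or to $\Pi_-(x_0)$.
\end{lemma}
\begin{proof}
Let $Y=1-\exp\big(-\Lambda(\varrho+|x-x_0|^2)\big)$ with $\Lambda$ large, and put
$$\|u\|_j=\sum_{|\iota|\leq j}\tau^{j-|\iota|}\|e^{-\tau Y}\p^\iota u\|_{L^2}.$$
We use three standard estimates, for $u$ supported close to $x_0$ and $\tau$ large.
\begin{itemize}
\item[(i)] If $L$ is a real elliptic operator of second order, then $\|u\|_2\leq C\tau^{1/2}\|Lu\|_0$. This is H\"ormander's Carleman estimate \cite[Sections 28.2, 28.3]{Ho}.
\item[(ii)] If $L$ is a first order system whose symbol at $x_0$ is injective at every nonzero complex covector, then $\|u\|_{j+1}\leq C\|Lu\|_j$. This follows by conjugating with $e^{-\tau Y}$, freezing the coefficients and using Plancherel's theorem.
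\item[(iii)] If $X$ is a real vector field with $XY(x_0)\neq0$, then $\tau\|u\|_j\leq C\|Xu\|_j$. For $j=0$, integrate $e^{-2\tau Y}X(u^2)$ by parts. For larger $j$, commute $X$ with derivatives.
\end{itemize}

Near $x_0$ we have $Y\geq|x-x_0|^2/C$ on $K$. Multiply $w$ by $\Theta(Y/s_1)$ with $s_1$ small, so that it is supported close to $x_0$. Define $\E(\tau)$ by \eqref{ME}, with $\delta=s_1$, in a chart whose last coordinate is $Y$. Write $\mathcal R$ for any quantity bounded by $C\tau^N\E(\tau)$. By Lemma~\ref{interp}, the norms $\|\cdot\|_j$ of the terms $\Q_l$ are of this type. So are those of the terms created by the cutoff. If we show that $\|w\|_0\leq\mathcal R$, then Lemma~\ref{vanish} gives $w=0$ near $x_0$, which contradicts $x_0\in K$.

\emph{Case} (B). Apply (ii) to the trace-free part of \eqref{strain}, and (i) to \eqref{mass}. This gives
$$\|Z\|_2\leq C\|\phi\|_1+\mathcal R,\qquad\tau\|\phi\|_1\leq C\tau^{1/2}\big(\|\phi\|_1+\|Z\|_2\big)+\mathcal R .$$
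Hence $\|w\|_0\leq\mathcal R$.

In case (C) the trace-free part of $S$ is nonzero, so $\|\phi\|_0\leq C\|Z\|_1+\mathcal R$ by \eqref{strain}. It is enough to bound $\|Z\|_1$.

\emph{Case} (C), $n\geq4$. Project \eqref{strain} onto the orthogonal complement of $\operatorname{span}(\mathrm{Id},S)$. Every nonzero complex combination of $\mathrm{Id}$ and $S$ has rank at least $3$. So (ii) applies to the resulting operator on $Z$, and $\|Z\|_1\leq\mathcal R$.

\emph{Case} (C), $n=3$. Suppose that $\mathbf n$ is normal to neither plane. Put $Z_0=Z\cdot e$ and $Z_\pm=Z\cdot a_\pm$. By \eqref{strain}, the restriction of $EZ$ to $\Pi_\pm$ is a multiple of the metric, modulo $\Q_1$. Thus, modulo $\Q_1$ and terms linear in $Z$,
\begin{equation}\label{CR}
\p_eZ_\pm=-\p_{a_\pm}Z_0,\qquad\p_{a_\pm}Z_\pm=\p_eZ_0 .
\end{equation}
Cross-differentiation shows that $(\p_e^2+\p_{a_\pm}^2)Z_0$ is linear in $(Z,\nabla Z)$ modulo $\Q_2$. The sum of these two operators is elliptic, so (i) gives
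$$\|Z_0\|_2\leq C\tau^{1/2}\|Z\|_1+\mathcal R .$$
For each sign, one of $e,a_\pm$ is not orthogonal to $\mathbf n$. By (iii) and \eqref{CR},
$$\tau\|Z_\pm\|_1\leq C\|Z_0\|_2+C\|Z\|_1+\mathcal R .$$
Adding, we get $\tau\|Z\|_1\leq C\tau^{1/2}\|Z\|_1+\mathcal R$, and so $\|Z\|_1\leq\mathcal R$.
\end{proof}

\subsection{Proof of Theorem~\ref{local}}
\begin{proof}[Proof of Theorem~\ref{local}]
In case (A) the jets of the first medium avoid $\Sigma$ near $p$. By Lemma~\ref{sigma}, $d\phi=0$, so $\phi=0$. By \eqref{conf} and Liouville's theorem, $\psi$ is a M\"obius map. It fixes a piece of $\p\Omega$ pointwise and preserves its sides, so it is the identity.

In cases (B) and (C), suppose that $p\in K$. Then $\nu(p)$ is an exterior normal. By Lemma~\ref{ucp}, we are in case (C) with $n=3$. One of the fields $\Pi_\pm$ has a smooth unit normal $\zeta$ with $\zeta(p)=\nu(p)$. Moreover, near $p$ every exterior normal close to $\nu(p)$ equals $\zeta$. We now find a shear-free surface in $K$, by an argument in the spirit of Bony's invariance theorem \cite{Bo}.

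Fix a small $\varepsilon>0$, so that $p$ is the only point of $K$ nearest to $y_0=p+\varepsilon\nu(p)$. For $s$ near $\varepsilon$, the map $x\mapsto x+s\zeta(x)$ has a smooth local inverse $\pi(\cdot,s)$. Let $\mathsf d$ be the Euclidean distance to $K$. For $y$ near $y_0$, every nearest point $x\in K$ is close to $p$, and $(y-x)/\mathsf d(y)$ is an exterior normal close to $\nu(p)$. Hence $y=x+\mathsf d(y)\zeta(x)$, that is, $x=\pi(y,\mathsf d(y))$. The nearest point is thus unique, so $\mathsf d$ is differentiable, with
$$\nabla\mathsf d(y)=\zeta\big(\pi(y,\mathsf d(y))\big).$$
This equation shows that $\mathsf d$ is smooth. The image of $\{\mathsf d=\varepsilon\}$ under $\pi(\cdot,\varepsilon)$ is a smooth surface through $p$, contained in $K\subset\Ob$. At each of its points $x$ it is touched by the ball of radius $\varepsilon$ about $x+\varepsilon\zeta(x)$. Its normal is therefore $\zeta$, and it is shear-free. This contradicts (C).

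In all cases $\psi=\mathrm{id}$ and $\phi=0$ near $p$. By \eqref{conf} and \eqref{second}, the two media agree there.
\end{proof}

\section{Global determination}\label{sec:global}
Since Theorem~\ref{local} leaves no gauge, it can be applied layer by layer as in \cite{SUV16}.

\begin{proof}[Proof of Theorem~\ref{global}]
For nearby boundary points, $T_j(x,y)$ is the least duration that $\mathcal T_j$ lists from $x$ to $y$. So Theorem~\ref{local} applies at every boundary point, and the closure $K$ of the set where the media differ is a compact subset of $\Omega$.

Suppose that $K\neq\emptyset$, and let $p$ maximize $\rho$ on $K$. If $d\rho(p)=0$, then $p$ is a strict local minimum of $\rho$ by \eqref{foliation}. It is then isolated in $K$, which is impossible because $K$ is the closure of an open set. Hence $\Omega'=\{\rho<\rho(p)\}$ has a smooth boundary near $p$. The media agree to infinite order on this boundary, so it is strictly convex for both.

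Let $\gamma_1$ be the short ray of the first medium between $x,y\in\p\Omega'$ near $p$, and continue it in both directions. For large $\Lambda$, the second derivative of $e^{\Lambda\rho}$ along rays is bounded below by a positive constant. So $\gamma_1$ reaches $\p\Omega$ at both ends. By \eqref{foliation}, $\rho\circ\gamma_1$ has only one critical point. Therefore $\gamma_1$ avoids $K$ before $x$ and after $y$.

Let $\gamma_2$ be a ray of the second medium with the same entry in $\mathcal T_2=\mathcal T_1$. At a boundary point, $\xi$ is determined by its tangential part, the last equation in \eqref{rays}, and whether the ray enters or exits. Thus $\gamma_2$ has the same initial state, final state and duration as $\gamma_1$. By uniqueness for \eqref{rays}, it coincides with $\gamma_1$ up to $x$ and from $y$ on. It therefore runs from $x$ to $y$ in the same short time.

So the local travel times of $\Omega'$ agree near $(p,p)$. The assumed condition (A), (B) or (C) implies the corresponding local condition for $\Omega'$ at $p$. Theorem~\ref{local} involves the domain only near $p$, and it gives $p\notin K$. This is a contradiction.
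\end{proof}

We close with two examples concerning the hypotheses.

\begin{remark}[Radial flows]
Suppose that $c=c(s)$ and $W=U(s)x/s$, with $s=|x|$, on a spherical shell inside $\Omega$, and that $U/s$ is not constant there. Let $\phi(s)$ be $C^1$-small and compactly supported in the shell. Put
$$a=(1+2U\phi'-\lambda\phi'^2)^{1/2},\qquad\psi(x)=x\,\exp\int_0^{|x|}(a-1)\,\frac{ds}s .$$
Then \eqref{conf} holds with $\mu=|\psi|^2/|x|^2$. The map $\psi$ is the identity off the shell exactly when $\int(a-1)\,ds/s=0$. This single constraint has the nonzero differential $\phi\mapsto\int U\phi'\,ds/s$ at $0$, so its solutions form an infinite-dimensional family. For each of them, \eqref{second} defines a medium with the same data $\mathcal T$, equal to the first one near $\p\Omega$.

Different $\phi$ give different media. Otherwise the two maps $\psi$ would differ by an isometry of $\alpha_1$ fixing an open set, so they would be equal, and then the two forms $d\phi$ would be equal too. Thus convexity and boundary values alone do not imply uniqueness. Here the concentric spheres are shear-free.
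\end{remark}

\begin{remark}[Flows with reciprocal travel times]
Let $A$ be a positive definite matrix with simple eigenvalues, and take
$$\Omega=\{x\cdot Ax<1\},\qquad W=\varepsilon Ax,\qquad c^2=1+|W|^2,$$
with $\varepsilon\neq0$ small. The form $\beta$ is the differential of a function that is constant on $\p\Omega$. So $T(x,y)=T(y,x)$, and differences of reciprocal times carry no information. However, the strain is $\varepsilon A$, and for $n=3$ the shear-free surfaces are pieces of planes. Theorem~\ref{global}\,(C) applies with $\rho=|x|^2$, and the medium is determined by $T$ and $W\cdot\nu$.

The medium $(c,-W)$ has the same data, an ambiguity that Eskin \cite{Es} observed in his model. The normal velocity therefore cannot be dropped from (C).
\end{remark}

\appendix
\section{Some useful lemmas}\label{sec:app}
Let $w\in C_c^\infty(\R^n)$ be vector valued, and let $\delta>0$. We put
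\begin{equation}\label{ME}
M(s)=\sup_{x_n\leq s}|w|,\qquad\E(\tau)=e^{-\delta\tau}+\sup_{s\geq0}e^{-\tau s}M(s)^{3/2}.
\end{equation}
The space $H^{-1}(x_n<s)$ is the dual of $H^1_0$ of the half-space.

\begin{lemma}\label{interp}
For every multi-index $\iota$, every $0<\vartheta<1$ and all $s$,
$$\sup_{x_n\leq s}|\p^\iota w|\leq C\|w\|^\vartheta_{H^{-1}(x_n<s)}\leq C'M(s)^\vartheta .$$
The constants depend on $w$ only through bounds for its support and for finitely many derivatives.
\end{lemma}
\begin{proof}
Choose $\chi\in C_c^\infty(\{x_n<0\})$ with integral $1$ and vanishing moments of orders $1,\dots,l-1$. For $x_n\leq s$ and $0<\varepsilon\leq1$, Taylor's formula gives
$$|\p^\iota w(x)|\leq\Big|\int\p^\iota w(x+\varepsilon y)\chi(y)\,dy\Big|+C\varepsilon^l\leq C\varepsilon^{-|\iota|-1-n/2}\|w\|_{H^{-1}(x_n<s)}+C\varepsilon^l .$$
Take $l$ large and optimize in $\varepsilon$. The second inequality holds because $w$ has compact support.
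\end{proof}

\begin{lemma}\label{vanish}
Suppose that $w=0$ for $x_n\leq0$, and that
$$\|w\|_{H^{-1}(x_n<s)}\leq C\tau^Ne^{\tau s}\E(\tau)$$
for all $s\geq0$ and all $\tau\geq\tau_*$. Then $M(s)=0$ for some $s>0$.
\end{lemma}
\begin{proof}
Let $\mathcal F(\tau)=e^{-\delta\tau}+\sup_{s\geq0}e^{-\tau s}M(s)^{9/8}$. Lemma~\ref{interp} with $\vartheta=8/9$ gives
$$\mathcal F(\tau)\leq C\tau^N\E(\tau)\leq C\tau^N\mathcal F(3\tau/4)^{4/3}.$$
So $\Phi(\tau)=C_1\tau^{3N}\mathcal F(\tau)$ satisfies $\Phi(4\tau/3)\leq\Phi(\tau)^{4/3}$ if $C_1\geq1$ is large. Since $w$ is flat on $x_n=0$, $\mathcal F(\tau)$ decays faster than any power of $\tau$. Choose $\tau_0\geq\max(1,\tau_*)$ with $\Phi(\tau_0)\leq e^{-1}$, and let $\tau_j=(4/3)^j\tau_0$. By induction, $\Phi(\tau_j)\leq e^{-\tau_j/\tau_0}$. Hence
$$M(s)^{9/8}\leq e^{\tau_j(s-1/\tau_0)}\to0\qquad\text{for }0\leq s<1/\tau_0 .\qedhere$$
\end{proof}

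In the last lemma $b(\omega)$ is a smooth positive multiple of $\omega\in S^{n-2}$, as in Section~\ref{sec:randers}.

\begin{lemma}\label{symbol}
Let $\mathsf k(y,\omega,s,m)$ be smooth, with finite seminorms
$$|\mathsf k|_N=\max_{|\iota|\leq N}\sup\,(1+|s|+|m|)^N|\p^\iota\mathsf k| .$$
Then the operators
$$\mathcal K^\pm u(y)=\int_{\pm s>0}\mathsf k(y,\omega,s,m)\,u\big(y+s(b(\omega),-m)\big)\,ds\,dm\,d\omega$$
map $L^2$ to $H^1$ with norm at most $C|\mathsf k|_N$, for some $N$. If $\mathsf k$ does not depend on $y$, their multipliers $a^\pm$ are continuous, and
$$|\xi|\,a^\pm(\xi)-\big\langle\pm i\,(b\cdot\zeta'-m\zeta_n\pm i0)^{-1},\ \mathsf k|_{s=0}\big\rangle\to0$$
as $|\xi|\to\infty$, uniformly in $\zeta=\xi/|\xi|$.
\end{lemma}
\begin{proof}
We treat the sign $+$. Take $s|b|$ and $q=-m/|b|$ as new variables in place of $s$ and $m$. This preserves the class of amplitudes, and the symbol becomes
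$$a(y,\xi)=\int_0^\infty\!\!\int\mathsf k\,e^{is|\xi|\ell}\,dq\,d\omega\,ds,\qquad\ell=\omega\cdot\zeta'+q\zeta_n .$$
All derivatives of $a$ in $(y,\xi)$ have the same form. By the Calder\'on-Vaillancourt theorem \cite{CV}, a symbol with bounded derivatives gives a bounded operator on $L^2$, with norm controlled by finitely many of them. For the first claim it is therefore enough to prove $|a|\leq C|\mathsf k|_N|\xi|^{-1}$.

Split $\mathsf k$ with the cutoff $\Theta(4\ell)$. Where $|\ell|\geq1/4$, two integrations by parts in $s$ give the contribution
$$\frac{i}{|\xi|}\int\frac{1-\Theta(4\ell)}{\ell}\,\mathsf k|_{s=0}\,dq\,d\omega+O(|\xi|^{-2}).$$
The gradient of $\ell$ in $(\omega,q)$ satisfies $|\nabla\ell|^2=1-(\ell-q\zeta_n)^2$ and $|\nabla\ell|\geq|\zeta_n|$. Hence $|\nabla\ell|^2\geq(2+4q^2)^{-1}$ where $|\ell|\leq1/2$. Integration by parts in $(\omega,q)$ shows that
$$\Psi(s,t)=\int\Theta(4\ell)\,\mathsf k\,e^{it\ell}\,dq\,d\omega$$
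and $\p_s\Psi$ are bounded by $C|\mathsf k|_N\langle t\rangle^{-2}$. The remaining contribution is $|\xi|^{-1}\int_0^\infty\Psi(t/|\xi|,t)\,dt$. This integral is bounded, and it converges to $\int_0^\infty\Psi(0,t)\,dt$ uniformly in $\zeta$. Both claims follow, since $\int_0^\infty e^{it\ell}\,dt=i(\ell+i0)^{-1}$.
\end{proof}

\end{document}
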